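# Explicit Gabidulin and higher-order MDS codes attaining the generalized Singleton bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed list size, we construct in deterministic polynomial time Gabidulin codes that attain the generalized Singleton bound exactly. In particular, they achieve list-decoding capacity in the rank metric. We also construct, in polynomial time and in every positive characteristic, higher-order MDS codes of every fixed order and maximally recoverable tensor codes with any fixed number of rows. These results follow from one explicit matrix $G$ for which $I_m\otimes G$ has generic rank on every subspace defined over the base field.

## 1. Introduction

For $x\in\mathbb F_{q^M}^n$, let $\operatorname{rk}(x)$ be the dimension of the $\mathbb F_q$-span of its coordinates. Call an $\mathbb F_{q^M}$-linear $[n,k]$ code **$L$-optimal** if
$$\sum_{j=0}^{\ell}\operatorname{rk}(y-c_j)>\ell(n-k)\tag{1}$$
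for all $1\le\ell\le L$, all words $y$, and all distinct codewords $c_0,\dots,c_\ell$. Every ball of radius $\frac{L}{L+1}(n-k)$ then contains at most $L$ codewords. This radius is the generalized Singleton bound [ST, GXYZ]. The same conclusion follows in the Hamming and sum-rank metrics, which dominate the rank metric.

A *Gabidulin code* is generated by a Moore matrix $(\alpha_i^{q^j})_{j<k,\,i<n}$, with the $\alpha_i$ independent over $\mathbb F_q$. A code is $\mathrm{MDS}(\ell)$ if every intersection of $\ell$ column spans of its generator matrix has the same dimension as for a matrix of indeterminates.

### Previous results

**Rank metric.** Some Gabidulin codes cannot be list decoded beyond half their distance [RW]. Guo, Xing, Yuan and Zhang [GXYZ] proved that *random* Gabidulin codes are $L$-optimal when $q\ge n-k-1$ and $M$ is a large multiple of $Ln^2$. They also proved that $M=\Omega_L(n^2)$ is necessary at constant rate for $L\ge2$. Yuan and Zhu [YZ] obtain capacity for random Gabidulin codes over arbitrary base fields.

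The explicit capacity-achieving codes of [GWX] are $\mathbb F_q$-linear subcodes of Gabidulin codes, with list-size bounds exponential in the inverse gap to capacity. To our knowledge, no polynomial-time construction of capacity-achieving Gabidulin codes was known.

**Hamming metric.** Generic Reed–Solomon codes are $\mathrm{MDS}(\ell)$ and attain the generalized Singleton bound [BGM]. Improving on [ST, Ro], Brakensiek, Dhar and Gopi [BDG] constructed $\mathrm{MDS}(\ell)$ codes over fields of size $n^{(\ell k)^{O(\ell k)}}$. At constant rate this is doubly exponential, whereas their lower bound is singly exponential.

Chatterjee, Ghosh, Guo, Gurjar, Raj and Zhang [CGG] recently constructed $\mathrm{MDS}(3)$ Reed–Solomon codes with quasipolynomial running time and symbol length. Alrabiah, Goyal and Guruswami [AGG] construct Reed–Solomon codes at a fixed gap $\eta$ from capacity in time $n^{O_\eta(1)}$. That guarantee does not give the exact bound.

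### New results

Throughout, $1\le k<n$. All constructions are deterministic and take time polynomial in the base field size and the extension degree $M$, with an absolute exponent.

**Theorem 1.** For every $L$ there is a computable constant $C_L$ with the following properties.

- (a) For every prime power $q$ and every $M\ge C_Ln^{17}$, one can construct an $L$-optimal $[n,k]$ code over $\mathbb F_{q^M}$.
- (b) If $M\mid q-1$ and $M\ge C_Ln^{19}$, one can construct an $L$-optimal $[n,k]$ Gabidulin code over $\mathbb F_{q^M}$.

For example, take $M=q-1$, where $q$ is the least admissible power of two, and take $L=\lceil1/\varepsilon\rceil$. This gives, in time $C(\varepsilon)n^{O(1)}$, Gabidulin codes with relative list-decoding radius $1-k/n-\varepsilon$ and list size $\lceil1/\varepsilon\rceil$.

**Theorem 2.** Let $p$ be any prime.

- (a) For $\ell\ge2$, one can construct an $[n,k]$ $\mathrm{MDS}(\ell)$ code over $\mathbb F_{p^M}$ with $M=O_\ell(n^{17})$.
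- (b) Consider $m\times n$ tensor codes with $a$ checks per column and $b$ checks per row. One can construct a maximally recoverable such code over $\mathbb F_{p^M}$ with $M=O_m(n^{17+am})$.

Here *maximally recoverable* means that the code corrects every erasure pattern corrected by some tensor code with the same parameters and characteristic [GHK].

Our constant $C_L$ is doubly exponential in a polynomial in $L$. A small additive loss removes it.

**Theorem 3.** There is an absolute constant $C$ with the following property. If $3L^6<n-k$, $M\mid q-1$ and $M\ge Cn^{22}$, one can construct an $[n,k]$ Gabidulin code satisfying (1) with right side $\ell(n-k-3L^6)$.

Taking $L=\lfloor n^{1/7}\rfloor$ gives gap $O(n^{-1/7})$ to capacity.

These theorems bound list sizes. We do not give an efficient list decoder, and our $\mathrm{MDS}(\ell)$ codes are not claimed to be Reed–Solomon codes. The exponents are not optimized.

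### The method

We start from the mechanism used by Martínez-Peñas and Lalitha [ML] for codes with availability. They keep the overlapping local constraints over a base field and eliminate them by base-field linear algebra. A single Moore-type matrix then has maximal rank on every subspace that remains. List decoding applies the same parity-check matrix to several errors at once, so we need this property for several copies of one matrix.

Write $\widehat G=I_m\otimes G$. For fields $F\subseteq K$, a subspace $W\subseteq F^m\otimes F^n$, and $G\in K^{r\times n}$, put
$$\nu(G,W)=\dim_K(\ker\widehat G\cap W_K),\qquad W_K=W\otimes_FK.$$
If $X$ is an $r\times n$ matrix of indeterminates, then $\nu(G,W)\ge\nu(X,W)$. Call $G$ **$m$-generic over $F$** if equality holds for all $W$. This implies $m'$-genericity for $m'\le m$.

**Theorem 4.** There is a computable function $c$ with the following property. Given $m$ and $1\le r\le n$, put $D=c(m)n^{17}$. In time $\operatorname{poly}(D)$ one can construct $G(u)\in\mathbb Z[u]^{r\times n}$ that is $m$-generic over every field, and such that all minors of $\widehat G(u)$ have degree less than $D$.

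Consequently, $G(\theta)$ is $m$-generic over $F$ whenever $\theta$ has degree at least $D$ over $F$.

Section 2 constructs a matrix whose rank falls short by at most $3m^5$. Section 3 removes this defect. Section 4 derives the coding theorems.

We repeatedly use the inequality
$$\nu(G,W)\le\nu(G,W')+\dim(W/W')\qquad(W'\subseteq W).\tag{2}$$

## 2. A matrix with bounded defect

In this section, $F$ contains a nonzero element $\gamma$ that is not a root of unity. Put $E=F^m$, and let $e_0,\dots,e_{n-1}$ be the standard basis of $F^n$. Call $W\subseteq E\otimes F^n$ **$r$-sparse** if
$$\dim\bigl(W\cap(S\otimes F^n)\bigr)\le r\dim S\qquad\text{for every subspace }S\subseteq E.$$
If $\nu(X,W)=0$, then $W$ is $r$-sparse, because $\widehat X$ maps $S\otimes F^n$ into a space of dimension $r\dim S$. Sparsity passes to subspaces and is preserved by $GL_n(F)$.

Define
$$R_h(t)=(\gamma^{ai}t^i)_{0\le a<h,\ 0\le i<n},\qquad R=R_r(1),\qquad T=R_n(1),$$
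and, with indeterminates $t_1,t_2,t_3$,
$$\Gamma=R\cdot\operatorname{diag}(t_3^{i^2})\cdot\operatorname{diag}(t_2^{i})\cdot T\cdot\operatorname{diag}(t_1^{2ni^2+i}).$$

**Proposition 5.** If $W$ is $r$-sparse, then $\nu(\Gamma,W)\le3m^5$.

Each diagonal factor will let us replace $W$ by a simpler sparse subspace. We first treat the subspaces reached at the end.

### 2.1 Moore determinants

The first lemma is the standard Moore determinant for the automorphism $z\mapsto\gamma z$; see [FS, GK]. The second adapts the root count of Guruswami and Kopparty [GK].

**Lemma 6.** Let $p_1,\dots,p_s\in F[z]$ be independent and of degree less than $N$. Then
$$\Delta(z)=\det\bigl(p_b(\gamma^az)\bigr)_{0\le a<s,\ 1\le b\le s}$$
is nonzero and has at most $s(N-s)$ nonzero roots, counted with multiplicity. In particular, $R_h(t)$ is injective on $Z_{F(t)}$ for every $Z\subseteq F^n$ of dimension at most $h$.

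*Proof.* A change of basis among the $p_b$ scales $\Delta$ by a nonzero constant. Choose a basis with distinct degrees $d_b$. The coefficient of $z^{\sum d_b}$ is a nonzero multiple of the Vandermonde determinant of the $\gamma^{d_b}$. Hence $\Delta\ne0$ and $\deg\Delta\le s(N-1)-\binom s2$.

A basis with distinct orders at zero shows that $z^{\binom s2}$ divides $\Delta$. This gives the root bound. For the last assertion, identify $F^n$ with the polynomials of degree less than $n$. ∎

**Lemma 7.** Suppose $W=\bigoplus_iV_i\otimes e_i$ is $r$-sparse, and the indices split into $b$ intervals on each of which $V_i$ is constant. Then $\nu(R,W)\le bm(m-1)$.

*Proof.* Put $V_i'=0$ at the first $m-1$ indices of each interval, and $V_i'=V_i$ elsewhere. Then $V'_{i+a}\subseteq V_i$ whenever $0\le a<m$ and $i+a<n$. By (2), it suffices to show that $\widehat R$ is injective on $\bigoplus V_i'\otimes e_i$.

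Suppose $\sum x_i\otimes e_i$ is a nonzero kernel vector in this space. By Reed–Solomon duality, $x_i=\kappa_ip(\gamma^i)$, where $\kappa_i\ne0$ and $p\in E[z]$ has degree less than $n-r$. Let $S$ be the span of the coefficients of $p$, and let $s=\dim S\ge1$. The coordinates of $p$ in a basis of $S$ are independent. Let $\Delta$ be their determinant from Lemma 6.

For $0\le i\le n-s$, the vectors $p(\gamma^i),\dots,p(\gamma^{i+s-1})$ lie in $S\cap V_i$. Thus $\Delta$ vanishes at $\gamma^i$ to order at least $s-\dim(S\cap V_i)$. Sparsity gives $\sum_i\dim(S\cap V_i)\le rs$. The number of nonzero roots is therefore at least
$$s(n-s+1)-rs>s(n-r-s),$$
contradicting Lemma 6. ∎

### 2.2 Degenerations that preserve sparsity

Fix nonnegative integer weights $w_0,\dots,w_{n-1}$. A grading $E=\bigoplus_{\lambda\ge0}E_\lambda$ by integers induces a grading of $Z=E\otimes F^n$ in which $E_\lambda\otimes e_i$ has degree $\lambda+w_i$.

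For $v\ne0$, let $\operatorname{in}v$ be its nonzero component of lowest degree. Let $\operatorname{in}W$ be the span of these initial forms for $v\in W$. It is homogeneous and has the same dimension as $W$.

The next lemma is an elementary form of semistable reduction, in the spirit of Langton [La].

**Lemma 8.**

- (a) For any grading, any matrix $G$, and a new indeterminate $t$,
$$\nu(G\operatorname{diag}(t^{w_i}),W)\le\nu(G,\operatorname{in}W).$$
- (b) If $W$ is $r$-sparse, then $E$ has a grading for which $\operatorname{in}W$ is $r$-sparse.
- (c) Suppose in (b) that $W=\bigoplus W_d$ is already homogeneous for another grading of this kind. The new grading of $E$ can be chosen compatible with the old one, so that $E=\bigoplus E_{\lambda,\mu}$. Then $\operatorname{in}W=\bigoplus_d\operatorname{in}W_d$.

*Proof.* (a) Choose a basis of $W$ whose initial forms are a basis of $\operatorname{in}W$. Write the matrix of $I_m\otimes G\operatorname{diag}(t^{w_i})$ on this basis. Multiply the $E_\lambda$-part of the output by $t^\lambda$, and divide the column of each basis vector $v$ by $t^{\deg\operatorname{in}v}$. These operations preserve rank. At $t=0$, the resulting polynomial matrix represents $\widehat G$ on $\operatorname{in}W$. Specialization cannot increase rank.

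(b) Associate to each grading of $E$ the integer
$$\Phi=\sum_{d\ge1}\dim(W\cap Z_{\ge d})-r\sum_{j\ge1}\dim E_{\ge j}.$$
Put $w^*=\max w_i$. Since $Z_{\ge d}\subseteq E_{\ge d-w^*}\otimes F^n$, sparsity gives $\Phi\le w^*\dim W$. Choose a grading that maximizes $\Phi$.

Suppose some $S$ satisfies
$$\dim\bigl(\operatorname{in}W\cap(S\otimes F^n)\bigr)>r\dim S.\tag{3}$$
The initial subspace of this intersection lies in $\operatorname{in}W\cap(\operatorname{in}S\otimes F^n)$. We may therefore assume that $S$ is homogeneous.

Choose a homogeneous complement of $S$. Keep its degrees and raise all degrees on $S$ by one. This replaces $Z_{\ge d}$ by $Z_{\ge d}+(S\otimes F^n)_{d-1}$. Hence $\dim(W\cap Z_{\ge d})$ increases by
$$\dim\bigl((\operatorname{in}W)_{d-1}\cap(S\otimes F^n)\bigr).$$
The first term of $\Phi$ thus increases by the left side of (3), and the subtracted term increases by the right side. This contradicts maximality.

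(c) Maximize $\Phi$ only over compatible gradings. For these, $\operatorname{in}W=\bigoplus\operatorname{in}W_d$ by dimension, so $\operatorname{in}W$ is homogeneous for both gradings. Taking initial subspaces for each grading in turn makes the violating subspace $S$ bihomogeneous. Choose a bihomogeneous complement and argue as before. ∎

### 2.3 Proof of Proposition 5

**Step 1: separate the coordinates.** Apply Lemma 8(b) with $w_i=2ni^2+i$, and put $W_1=\operatorname{in}W$. A nonzero difference
$$w_i-w_j=(i-j)\bigl(2n(i+j)+1\bigr)$$
determines $(i,j)$: its residue modulo $2n$ gives $i-j$, and then its value gives $i+j$.

Call a degree $d$ *mixed* if $d=\lambda+w_i=\lambda'+w_j$ with $i\ne j$ and $E_\lambda,E_{\lambda'}\ne0$. Each pair $\{\lambda,\lambda'\}$ gives at most one mixed degree, so there are at most $\binom m2$ of them. Also, $\dim Z_d\le m$ for every $d$.

Discard the mixed components of $W_1$. This leaves a sparse subspace $W_1'$ of codimension at most $m^3/2$, which is a direct sum of subspaces of the spaces $E\otimes e_i$.

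**Step 2: obtain invariance under a shift.** The space $W_1'$ is invariant under $I\otimes\operatorname{diag}(\gamma^i)$. Hence $\widehat TW_1'$ is invariant under $I\otimes\tau$, where $\tau=T\operatorname{diag}(\gamma^i)T^{-1}$. Since $(\tau x)_a=x_{a+1}$ for $a<n-1$, we have
$$\tau e_i=e_{i-1}+c_ie_{n-1}$$
for some scalars $c_i$, where $e_{-1}=0$.

Apply Lemma 8(b) with $w_i=i$, obtaining a grading $E=\bigoplus E_\lambda$ and a sparse space $W_2=\operatorname{in}(\widehat TW_1')$. The shift $\sigma:e_i\mapsto e_{i-1}$ lowers degree by one, while $\tau-\sigma$ does not lower degree. Thus $(I\otimes\sigma)\operatorname{in}v$ is either zero or the initial form of $(I\otimes\tau)v$. It follows that $W_2$ is invariant under $I\otimes\sigma$.

Identify $(W_2)_d$ with a subspace $Y_d\subseteq E$ through
$$\sum_{\lambda:\ 0\le d-\lambda<n}y_\lambda\otimes e_{d-\lambda}\longmapsto\sum_\lambda y_\lambda.$$
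Shift invariance says that deleting the $E_d$-component maps $Y_d$ into $Y_{d-1}$.

As $d$ decreases through the integers, $\dim Y_d$ starts and ends at zero. Its total decrease is at most $\sum_d\dim E_d=m$, so its total increase is also at most $m$. If $Y_d\ne Y_{d-1}$, then either $E_d\ne0$ or the dimension increases. Hence $Y_d$ changes at most $2m$ times.

**Step 3: separate the coordinates again.** Apply Lemma 8(c) to $W_2$ with $w_i=i^2$, obtaining a sparse space $W_3=\bigoplus_d\operatorname{in}((W_2)_d)$.

In old degree $d$, the piece $E_{\lambda,\mu}$ receives new degree $\mu+(d-\lambda)^2$. For two distinct nonzero pieces, the difference is a nonzero affine function of $d$. Call its real root, if it has one, *critical*. There are at most $\binom m2$ critical values.

For a noncritical integer $d$, the pieces have distinct new degrees. Therefore
$$\operatorname{in}((W_2)_d)=\bigoplus_\lambda Y_{d,\lambda}\otimes e_{d-\lambda},\qquad Y_{d,\lambda}\subseteq E_\lambda.$$
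The tuple $(Y_{d,\lambda})_\lambda$ depends only on $Y_d$ and on the order of the pieces.

Discard the components with critical $d$, and set $Y_{d,\lambda}=0$ for those $d$. The remaining sparse space $W_3'$ has codimension at most $m^3/2$ in $W_3$.

The tuple changes between $d-1$ and $d$ only if $Y_d\ne Y_{d-1}$ or $[d-1,d]$ contains a critical value. This happens at most $2m+m(m-1)\le2m^2$ times. Now
$$W_3'=\bigoplus_iV_i\otimes e_i,\qquad V_i=\bigoplus_\lambda Y_{i+\lambda,\lambda}.$$
There are at most $m$ values of $\lambda$, so $V_i$ changes at most $2m^3$ times. Lemma 7 with $b\le3m^3$ gives $\nu(R,W_3')\le3m^4(m-1)$.

Finally, apply Lemma 8(a) at each step and (2) at the two deletions:
$$\nu(\Gamma,W)\le m^3+3m^4(m-1)\le3m^5.\qquad∎$$

## 3. Removing the defect

We now prove Theorem 4. Fix a field $F$ and a subspace $W$. From a basis of $W$, select a maximal subset whose images under $\widehat X$ are independent. By (2), it suffices to treat its span. We may thus assume that $\nu(X,W)=0$.

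Let $\gamma$ be an indeterminate, and let $K$ be the algebraic closure of $F(\gamma,t_1,t_2,t_3)$. Proposition 5, applied over $F(\gamma)$, gives $\nu(\Gamma,W)\le c_0:=3m^5$.

Let the columns of $B_0$ be a basis of $W$. Choose $P\in K^{\dim W\times mr}$ such that $\det(P\widehat XB_0)\ne0$ and $P\widehat\Gamma B_0$ has corank at most $c_0$. Both conditions are nonempty and Zariski open, so they can be met together. Then
$$f(Y)=\det\bigl(P(\widehat\Gamma+\widehat Y)B_0\bigr)$$
is a nonzero polynomial in an $r\times n$ matrix $Y$. We seek an explicit $Y$, independent of $W$, with $f(Y)\ne0$.

Write $P\widehat\Gamma B_0=Q_0+U_0V_0$, where $Q_0$ is invertible and $U_0$ has $c_0$ columns. The identity $\det(I+AB)=\det(I+BA)$ gives
$$f(Y)=\det Q_0\cdot\det\left(I+\begin{pmatrix}\widehat YB_0\\V_0\end{pmatrix}Q_0^{-1}\begin{pmatrix}P&U_0\end{pmatrix}\right).$$
So, up to a nonzero constant,
$$f(Y)=\det\begin{pmatrix}I-\widehat YN&\widehat YB\\C&Q\end{pmatrix},\tag{4}$$
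where $N,B,C,Q$ are matrices over $K$ and $Q$ is $c\times c$, with $c=c_0$.

### 3.1 A correction of bounded rank exists

**Lemma 9.** There is $Y\in K^{r\times n}$ with $f(Y)\ne0$ and
$$\operatorname{rank}Y\le\rho:=m^3c_0(5m^6)^{m^2}.$$

The proof uses a dichotomy familiar from Amitsur's work [Am]: either some combination of given operators has small rank, or their values can be made independent.

*Proof.* **Removing combinations of small rank.** Write
$$N=\sum_{i=1}^pA_i\otimes N_i,\qquad A_i\in K^{m\times m},\quad N_i\in K^{n\times r},\quad p\le m^2.$$
Suppose $N_\lambda=\sum\lambda_iN_i$ has rank at most $4m^5c$ for some $\lambda\ne0$. We may assume that $\lambda_p=1$. Then
$$N=N'+A_p\otimes N_\lambda,\qquad N'=\sum_{i<p}(A_i-\lambda_iA_p)\otimes N_i.$$
Factor $A_p\otimes N_\lambda=B'C'$ with inner dimension at most $4m^6c$. By a Schur complement, (4) equals
$$\det\begin{pmatrix}I-\widehat YN'&\widehat YB&\widehat YB'\\C&Q&0\\C'&0&I\end{pmatrix}.$$
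This again has the form (4). The number $p$ has dropped by one, and $c$ has grown by a factor of at most $5m^6$.

After at most $m^2$ repetitions, we have $c\le c_0(5m^6)^{m^2}$ and
$$\operatorname{rank}N_\lambda>4m^5c\qquad\text{for all }\lambda\ne0.\tag{5}$$
We allow $p=0$.

**The relevant matrix function.** Write $B=(I_m\otimes b)B_1$ and $C=C_1(I_m\otimes a)$. Here $b$ has independent columns $b_1,\dots,b_\beta\in K^n$, the matrix $a$ has $\alpha$ independent rows of length $r$, and $\alpha,\beta\le mc$. When $I-\widehat YN$ is invertible, put
$$\Theta(Y)=(I_m\otimes a)(I-\widehat YN)^{-1}\widehat Y(I_m\otimes b).$$
Then
$$f(Y)=\det(I-\widehat YN)\det\bigl(Q-C_1\Theta(Y)B_1\bigr).$$
Choose $Y_0$ with $f(Y_0)\det(I-\widehat Y_0N)\ne0$. It suffices to find $Y$ of rank at most $m^3c$ such that $\widehat YN$ is nilpotent and $\Theta(Y)=\Theta(Y_0)$.

Let $\mathcal A$ be the unital algebra generated by the $A_i$. For a word $\omega=i_1\cdots i_s$, put $A_\omega=A_{i_1}\cdots A_{i_s}$. Build a set $\Omega$ of words by starting with the empty word and adding $i\omega$, for $\omega\in\Omega$, whenever $A_iA_\omega$ is outside the current span. This gives a basis $(A_\omega)_{\omega\in\Omega}$ of $\mathcal A$. We have $|\Omega|\le m^2$, and $\Omega$ is closed under taking suffixes.

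The inverse of $I-\widehat Y_0N$ lies in the algebra $\mathcal A\otimes K^{r\times r}$. Hence
$$\Theta(Y_0)=\sum_{\omega\in\Omega}A_\omega\otimes T_\omega$$
for some $T_\omega\in K^{\alpha\times\beta}$.

**Choosing independent vectors.** We claim that there are vectors $y_{\omega,j}\in K^r$, for $\omega\in\Omega$ and $1\le j\le\beta$, such that:

1. $ay_{\omega,j}$ is column $j$ of $T_\omega$;
2. all the vectors $b_j$ and $N_iy_{\omega,j}$ together are independent.

For $p=0$ this follows from the surjectivity of $a$. Otherwise, choose the $y_{\omega,j}$ one at a time. The vectors already listed in condition 2 span a space $Z$ of dimension at most $mc(1+m^4)\le2m^5c$.

By (5), for each $\lambda\ne0$ the space $\{y:N_\lambda y\in Z\}$ has codimension greater than $2m^5c$. The union of these spaces over $[\lambda]\in\mathbb P^{p-1}$ has codimension greater than $2m^5c-(p-1)\ge mc$. It therefore cannot contain the affine space prescribed by condition 1, which has codimension $\alpha\le mc$. This proves the claim.

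**Defining $Y$.** Put
$$Yb_j=y_{\varnothing,j},\qquad
YN_iy_{\omega,j}=\begin{cases}y_{i\omega,j}&i\omega\in\Omega,\\0&\text{otherwise},\end{cases}$$
and let $Y$ vanish on a complement of the span of these arguments. Its image is spanned by the $y_{\omega,j}$, so its rank is at most $m^3c$.

All sufficiently long products of the operators $YN_i$ vanish, so $\widehat YN$ is nilpotent. Since $\Omega$ is closed under suffixes, $YN_{i_1}\cdots YN_{i_s}Yb_j$ equals $y_{i_1\cdots i_s,j}$ if the word is in $\Omega$, and equals zero otherwise. Expanding the inverse as a finite geometric series gives
$$\Theta(Y)=\sum_{\omega\in\Omega}A_\omega\otimes T_\omega=\Theta(Y_0).\qquad∎$$

### 3.2 Making the correction explicit

Return to the original form (4), with $c=c_0$. By Lemma 9, $f(UV)\ne0$ for some $U\in K^{r\times\rho}$ and $V\in K^{\rho\times n}$. For all matrices $U,V$ of these shapes,
$$f(UV)=\det\begin{pmatrix}I-\widehat VN\widehat U&\widehat VB\\C\widehat U&Q\end{pmatrix}.\tag{6}$$
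For invertible $Q$, this follows from Schur complements and $\det(I+AB)=\det(I+BA)$. It then holds for all $Q$ as a polynomial identity.

Put $h=m^2\rho+mc_0$. With $U$ fixed, (6) depends on $V$ only through its restriction to the span of the columns of the blocks of $N\widehat U$ and $B$. This is a subspace of $K^n$ of dimension at most $h$. By Lemma 6, $R_h(t_4)$ is injective on it. We may therefore replace $V$ by $V'R_h(t_4)$, for a suitable $V'$ over $K(t_4)$, without changing (6).

Now fix this new $V$ and apply the same argument to rows. We may replace $U$ by $R_h'(t_5)^{\mathsf T}U'$, where $R_h'$ consists of the first $r$ columns of $R_h$. Consequently,
$$f\bigl(R_h'(t_5)^{\mathsf T}Y'R_h(t_4)\bigr)$$
is a nonzero polynomial in $t_4,t_5$ and an $h\times h$ matrix $Y'$.

In the determinant defining $f$, each entry of $Y'$ multiplies a matrix of rank at most $m$. Its degree is therefore at most $m$. Thus the substitution
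$$Y'_{ij}=t_6^{(m+1)^{ih+j}}\qquad(0\le i,j<h)$$
keeps the polynomial nonzero. We have shown that
$$G_*=\Gamma+R_h'(t_5)^{\mathsf T}\,Y'(t_6)\,R_h(t_4)$$
is $m$-generic over every field. This matrix has integer polynomial entries and depends only on $m,r,n$.

It remains to pass to one variable. A minor of $\widehat G_*$ has size at most $mn$. Up to computable factors depending only on $m$, the degrees are bounded as follows.

| Variable | $\gamma$ | $t_1$ | $t_2$ | $t_3$ | $t_4$ | $t_5$ | $t_6$ |
|---|---|---|---|---|---|---|---|
| Entry | $n^2$ | $n^3$ | $n$ | $n^2$ | $n$ | $n$ | $1$ |
| Minor | $n^3$ | $n^4$ | $n^2$ | $n^3$ | $n^2$ | $n^2$ | $n$ |

Let $d_0,\dots,d_6$ be strict upper bounds of these orders for the minors. Replace the $j$th variable by $u^{d_0\cdots d_{j-1}}$. This substitution is injective on polynomials obeying the bounds. By Cauchy–Binet, these include all minors of $\widehat G_*B_0$.

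The resulting minors have degree less than $\prod d_j\le c(m)n^{17}$. The displayed formulas compute $G(u)$ in time polynomial in this bound. This proves Theorem 4. ∎

## 4. The codes

We use the fact that $\mathbb F_{q^M}$, together with an element of degree $M$, can be constructed deterministically in time $\operatorname{poly}(q,M)$ [Sh].

### 4.1 Genericity implies optimal list decoding

The bound for matrices of indeterminates is known [BGM, GXYZ]. We give a short direct proof in the form needed here.

**Lemma 10.** Let $K=\mathbb F_{q^M}$ and $r=n-k$. If $H\in K^{r\times n}$ is $L$-generic over $\mathbb F_q$, then $\ker H$ is an $L$-optimal $[n,k]$ code.

*Proof.* By $1$-genericity, $H$ has rank $r$. Let $x_j=y-c_j$, for $0\le j\le\ell\le L$, be distinct errors. Expand $x_j$ in a basis of $K/\mathbb F_q$. Its coefficient vectors span a space $V_j\subseteq\mathbb F_q^n$ of dimension $\operatorname{rk}(x_j)$, and $x_j\in(V_j)_K$.

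For an $r\times n$ matrix $Y$, define
$$\varphi_Y:\bigoplus_{j=0}^\ell(V_j)_K\longrightarrow(K^r)^{\ell+1}/\text{diagonal},\qquad(v_j)_j\longmapsto(Yv_j)_j.\tag{7}$$
This is $I_\ell\otimes Y$ composed with the map $(v_j)_j\mapsto(v_j-v_0)_{j\ge1}$, which is defined over $\mathbb F_q$. Hence $\varphi_H$ has generic rank. Its kernel contains the nonzero vector $x=(x_j)_j$.

We show that $\varphi_H$ is surjective. The functionals annihilating its image form the space $\mathcal U$ of tuples of row vectors $(u_j)_j$ satisfying
$$\sum_ju_j=0,\qquad u_jHV_j=0\ \text{ for all }j.$$
For $u\in\mathcal U$ and every $Y$, we have $u\varphi_Y(x)=0$. Otherwise, border a maximal nonzero minor of $\varphi_H$ by $u$ and $x$. The corresponding minor of $\varphi_H+t\varphi_Y$ has nonzero coefficient of $t$, so $\varphi_{H+tY}$ would exceed the generic rank.

Thus $\sum_ju_jYx_j=0$ for all $Y$. Equivalently, $\sum_jx_{j,i}u_j=0$ for each coordinate $i$. It follows that $(x_{j,i}u_j)_j\in\mathcal U$. Iterating gives $(g(x_j)u_j)_j\in\mathcal U$ for every polynomial $g$ on $K^n$.

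The $x_j$ are distinct, so $g$ can be chosen to equal one at any given $x_j$ and zero at the others. The zero-sum condition then gives $u_j=0$. Hence $\mathcal U=0$.

The map $\varphi_H$ is therefore surjective and has nonzero kernel. This gives $\sum_j\dim V_j>\ell r$. ∎

Theorem 1(a) follows by taking $H=G(\theta)$ from Theorem 4, with $m=L$ and $\theta$ of degree $M$.

### 4.2 Passing to a Moore matrix

**Lemma 11.** Suppose $G(u)\in\mathbb F_q[u]^{r\times n}$ and all minors of $\widehat G(u)$ have degree less than $D$. Let $M\mid q-1$ and $M\ge mr^2D$. In time $\operatorname{poly}(q,n)$ one can find $\alpha_0,\dots,\alpha_{n-1}\in\mathbb F_{q^M}$ such that $H=(\alpha_i^{q^j})_{j<r,\,i<n}$ satisfies
$$\nu(H,W)\le\nu(G(u),W)\qquad\text{for all }W\subseteq\mathbb F_q^m\otimes\mathbb F_q^n.$$

*Proof.* Let $g$ generate $\mathbb F_q^*$, let $\theta^M=g$, and put $\zeta=g^{(q-1)/M}$. Then $\theta^{q^j}=\zeta^j\theta$. Since $\zeta$ has order $M$, the element $\theta$ has degree $M$.

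The Chinese remainder theorem for the moduli $(z-\zeta^j)^D$ gives polynomials $a_i\in\mathbb F_q[z]$ of degree less than $rD$ with
$$a_i\bigl(\zeta^j(1+u)\bigr)\equiv G_{ji}(u)\pmod{u^D}\qquad(0\le j<r).$$
Put $\alpha_i=a_i(\theta)$ and $A(z)=(a_i(\zeta^jz))_{j,i}$. Then $H=A(\theta)$.

Let $B_0$ be a basis matrix of $W$. Take a nonzero minor of $\widehat G(u)B_0$, and let $\Delta(z)$ be the corresponding minor of $\widehat A(z)B_0$. The first has degree less than $D$ and is congruent to $\Delta(1+u)$ modulo $u^D$. Hence $\Delta\ne0$. Since $\deg\Delta<mr^2D\le M$, we have $\Delta(\theta)\ne0$. ∎

**Proof of Theorem 1(b).** Apply Lemma 11 to the matrix of Theorem 4, with $m=L$ and $r=n-k$. The resulting Moore matrix $H$ is $L$-generic.

In particular, $Hv\ne0$ for every nonzero $v\in\mathbb F_q^n$, so the $\alpha_i$ are independent over $\mathbb F_q$. The dual of a Gabidulin code is a Gabidulin code [Ga]. Explicitly, any nonzero solution $\beta$ of the $n-1$ equations
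$$\sum_i\beta_i\alpha_i^{q^j}=0\qquad(1-k\le j<r)$$
gives evaluation points for $\ker H$. This code is $L$-optimal by Lemma 10. ∎

### 4.3 Proof of Theorem 2

(a) Take as generator matrix an $(\ell-1)$-generic $k\times n$ matrix $G=G(\theta)$. For any $\ell$ subspaces $V_j\subseteq\mathbb F_p^n$, extended to $\mathbb F_{p^M}$, the corresponding map (7) satisfies
$$\dim\bigcap_jG(V_j)=\dim\ker\varphi_G-\sum_j\dim(\ker G\cap V_j).$$
Every term on the right has its generic value. Taking coordinate subspaces gives $\mathrm{MDS}(\ell)$. Allowing all subspaces gives the stronger property $\mathrm{MRD}(\ell)$ of [GXYZ].

(b) Let $A=(z_{ij})$ be an $a\times m$ matrix of indeterminates, and let $G(u)$ be the $m$-generic $b\times n$ matrix of Theorem 4. A pattern $\mathcal E$ is correctable exactly when it indexes independent columns of the parity-check matrix
$$\begin{pmatrix}A\otimes I_n\\I_m\otimes G(u)\end{pmatrix}.$$
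Put $F=\mathbb F_p(z_{ij})$ and $W=F^{\mathcal E}\cap(\ker A\otimes F^n)$. If some tensor code in characteristic $p$ corrects $\mathcal E$, then $\nu(X,W)=0$. Theorem 4 gives $\nu(G(u),W)=0$.

Some full-size minor on the columns $\mathcal E$ is therefore nonzero. It has degree less than $D$ in $u$ and at most $n$ in each $z_{ij}$. Substitute powers of one variable as in Section 3.2, and evaluate at an element of degree $M=D(n+1)^{am}$. This preserves all these minors simultaneously, as well as the ranks of $A$ and $G$. ∎

### 4.4 Proof of Theorem 3

Put $r_0=n-k-3L^6$ and $F=\mathbb F_q(\gamma)$. Stack the matrix $\Gamma$ with $r_0$ rows on top of $R_{3L^6}(t_4)$.

Let $m\le L$, and let $W\subseteq F^m\otimes F^n$ be $r_0$-sparse. The kernel of $\widehat\Gamma$ on $W$ has dimension at most $3m^5$. The length-$n$ components of its vectors span a space of dimension at most $3m^6$. By Lemma 6, the added rows are injective on this space. Thus the stacked matrix has $\nu=0$ on $W$.

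The relevant minors have size at most $Ln\le n^2$. The substitution of Section 3.2, applied to $\gamma,t_1,\dots,t_4$, therefore gives $D=O(n^{19})$ with an absolute constant. Lemma 11 applies when $M\ge Cn^{22}$. It gives a Moore matrix $H$ with $\nu(H,W)=0$ for every $\mathbb F_q$-subspace $W$ that is $r_0$-sparse over $F$, with $m\le L$. Lines are sparse, so the $\alpha_i$ are independent and $\ker H$ is an $[n,k]$ Gabidulin code.

Suppose that distinct errors $x_0,\dots,x_\ell$ violate the claimed bound. Define $V_j$ as in Lemma 10, extend these spaces to $F$, and write $V_B=\bigcap_{j\in B}V_j$. Choose a minimal set $J$ with $|J|\ge2$ and
$$\sum_{j\in J}\dim V_j-\dim V_J\le(|J|-1)r_0.\tag{8}$$
By minimality, every nonempty proper subset $B\subset J$ satisfies
$$\dim V_B\le\sum_{j\in B}\dim V_j-(|B|-1)r_0.\tag{9}$$

Let $W$ be the image of $\bigoplus_{j\in J}V_j$ in $(F^J/\langle\mathbf1\rangle)\otimes F^n$. It is defined over $\mathbb F_q$, and the errors give a nonzero vector witnessing $\nu(H,W)>0$. It remains to show that $W$ is $r_0$-sparse. We use a partition argument of Chen and Zhang [CZ].

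Let $S\subseteq F^J/\langle\mathbf1\rangle$ have dimension $s\ge1$, and let $\widetilde S$ be its preimage in $F^J$. The coordinate functionals $\xi_j$ on $\widetilde S$ are nonzero and span its dual. Choose a basis $\xi_{j_0},\dots,\xi_{j_s}$. Put $j$ in $B_h$ if $h$ is least with $\xi_j\in\langle\xi_{j_0},\dots,\xi_{j_h}\rangle$. This partitions $J$ into $s+1$ nonempty sets.

A tuple $(v_j)\in(\widetilde S\otimes F^n)\cap\bigoplus V_j$ is determined by $v_{j_0},\dots,v_{j_s}$. If the first $h$ of these vanish, every $v_j$ with $j\in B_h$ is a nonzero scalar times $v_{j_h}$. In that case $v_{j_h}\in V_{B_h}$.

By (8) and (9), the space of these tuples has dimension at most
$$\sum_{h=0}^s\dim V_{B_h}\le\sum_{j\in J}\dim V_j-(|J|-s-1)r_0\le\dim V_J+sr_0.$$
Quotienting by the constant tuples gives $\dim(W\cap(S\otimes F^n))\le sr_0$. Thus $W$ is sparse, a contradiction. ∎
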